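\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{intro}{Theorem}
\newtheorem*{introq}{Question}
\newtheorem*{introcor}{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{The inverse Galois problem for $E_8(2)$}
\author{Claude}
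\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Abstract}

We show that the finite simple group $E_8(2)$ is the Galois group of a
regular extension of $\Q(X)$.  The proof uses a rigid triple made of a
root element, an element of order $5$ and an element of order $38$.
Rigidity is established without character theory, by a study of
pentagons in the geometry of root subgroups.  The triple lifts to
$\Z_2$.  As a corollary, $E_8(2)$ and the profinite group $E_8(\Z_2)$
are Galois groups over $\Q$.

\section*{Introduction}

The inverse Galois problem, which goes back to Hilbert, asks whether
every finite group is a Galois group over $\Q$.  The following case has
received particular attention; see \cite{gar} and \cite{yun}.

\begin{introq}
Let $p$ be a prime.  Is the finite simple group $E_8(p)$ a Galois group
over $\Q$?
\end{introq}

Malle gave a positive answer for the primes $p\geq 7$ of order $15$ or
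$30$ modulo $31$ \cite[Thm.~II.8.10]{mm}.  Yun~\cite{yun} obtained all
sufficiently large $p$ from his construction of motives of type $E_8$,
and Guralnick and Malle~\cite{gm} then treated every $p\geq 7$.  The
last two results come from a cover of the line whose local monodromies
are an involution, a unipotent element of type $4A_1$ and a regular
unipotent element.  This triple cannot be adapted to characteristic
$2$.  There the elements of type $4A_1$ are themselves involutions, and
two involutions generate a dihedral group.

Here we answer the question for $p=2$, a case which to our knowledge
was open.  We prove the following.

\begin{intro}
There is a Galois extension of $\Q(X)$ with group $E_8(\Z_2)$ which is
regular over $\Q$ and unramified outside $X=0,1,\infty$.  Its
subextension with group $E_8(2)$ has ramification indices $2$, $5$ and
$38$.
\end{intro}

Specializing $X$ gives number fields.

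\begin{introcor}
The groups $E_8(2)$, $E_8(\Z/2^m\Z)$ for all $m\geq1$, and $E_8(\Z_2)$
are Galois groups over $\Q$.
\end{introcor}

We apply the rigidity criterion to three conjugacy classes of the
algebraic group, of dimensions $58$, $200$ and $238$.  These add up to
$2\dim E_8$, which is the extreme case of Scott's
inequality~\cite{scott}.  The first class consists of root elements.
Their role is like that of the pseudo-reflections in Belyi's treatment
of the classical groups~\cite{belyi}.  As in \cite{gm}, we show that
the triples with product $1$ form a single orbit under the algebraic
group.  In \cite{gm} this is done by estimating a character sum with
the help of a computer.  Our argument is geometric and uses no machine
computation.

The main observation is as follows.  Let $u$ be a root element, let $y$
have order $5$, and suppose that $uy$ is a general semisimple element
whose centralizer has type $A_1$.  Then $uy$ acts by scalars on $56$
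lines of the root geometry.  Each of these lines has a point $V$ which
is not opposite to $u$, and then $V,yV,\dots,y^4V$ is a pentagon.
Pentagons can be classified, and this leads to uniqueness.  For
existence we start from the standard pentagon and build a family of
pairs $(u,y)$ whose products run through Steinberg's cross-section in
a Levi subgroup of type $E_7$.

We work in characteristic $2$ throughout, and the primes $3$ and $5$
are not treated.  The proof does not produce an explicit polynomial.

\section*{Notation}

Let $k=\bar{\F}_2$, and let $G$ be the simple algebraic group of type
$E_8$ over $k$, with its split $\F_2$-structure.  Varieties over $k$
are identified with their sets of $k$-points.  We fix a split maximal
torus $T$, and write $W$ for the Weyl group and $x_\alpha(c)$ for the
usual elements of the root subgroups.  Roots satisfy
$\ip{\alpha}{\alpha}=2$.  The unipotent radical of a group $P$ is
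$R_u(P)$.

The Lie algebra $\g$ has root spaces $\g_\alpha=ke_\alpha$.  It is an
irreducible $G$-module, and it carries a nondegenerate invariant
symmetric form $(\ ,\ )$ with $(e_\alpha,e_{-\alpha})=1$.  For a root
$\alpha$, let $\g_1(\alpha)$ be the sum of the $56$ spaces $\g_\delta$
with $\ip{\delta}{\alpha}=1$.

We write $\UU$ for the class of root elements of $G$.  They are
involutions, and $\dim\UU=58$.  The classification of elements of
finite order by Kac coordinates~\cite{serre:kac} shows that $G$ has
exactly one class of elements of order $5$ with centralizer of
dimension $48$.  We call it $\YY$.  The centralizer is connected, of
type $A_4A_4$.

\section{Rigid triples containing a root element}

We begin with some standard facts about the geometry of root subgroups;
see \cite{coop} and \cite{ci}.  They can be checked on root spaces,
because any two parabolic subgroups contain a common maximal torus.

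A {\em root vector} is a $G$-conjugate of $e_\alpha$, and a {\em point}
is the span of a root vector.  There is an equivariant bijection $\exp$
from root vectors to $\UU$, with
\[
\exp(e)v=v+[e,v]+(e,v)e \qquad (v\in\g).
\]
If $\exp(e)v=v$, then $(e,v)=0$.  If $\exp(e)$ lies in a parabolic
subgroup $P$, then $e\in\Lie P$.

A pair of distinct points $ke,kf$ is conjugate to a pair
$\g_\alpha,\g_\delta$.  It is called {\em collinear}, {\em symplectic},
{\em special} or {\em opposite} according as $\ip{\alpha}{\delta}$ is
$1$, $0$, $-1$ or $-2$.  The pair is opposite if and only if
$(e,f)\neq0$.

\begin{itemize}
\item In the first two cases $\exp(e)$ fixes $f$.  In the collinear
case every nonzero vector of $ke+kf$ is a root vector, and this space
is called a {\em line}.  Moreover $\exp(e+f)=\exp(e)\exp(f)$, whence
\begin{equation}
(\exp(e)-1)(\exp(f)-1)v=(e,v)f+(f,v)e.
\label{eq:line}
\end{equation}
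\item In the special case $z=[e,f]$ is a root vector collinear with $e$
and $f$, and $(\exp(e)\exp(f))^2=\exp(z)$.  The vector $e+f$ is not a
root vector.
\item In the opposite case $\exp(ke)$ and $\exp(kf)$ generate a group
$\SL_2$.
\end{itemize}

The points collinear with $\g_\alpha$ lie in $\g_1(\alpha)+\g_\alpha$,
and the lines through $\g_\alpha$ form an irreducible variety of
dimension $27$.  The span of a set of pairwise collinear points has a
parabolic stabilizer.

\begin{defn}
Let $(u,y)\in\UU\times\YY$, write $u=\exp(e)$, and let
$\Gamma=\langle u,y\rangle$.  We say that $(u,y)$ is {\em full} if the
$\Gamma$-orbit of $e$ spans $\g$.
\end{defn}

This is an open condition.  If it holds, then $\Gamma$ lies in no
proper parabolic subgroup, its centralizer in $G$ is trivial, and
$\g^\Gamma=0$.  Furthermore, the multiplication map
\[
\mu:\UU\times\YY\to G
\]
is smooth at every full pair.  Indeed, the image of its differential
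contains $(1-u)\g+u(1-y)\g$, and the orthogonal complement of this
space is $\g^\Gamma$.

\begin{prop}
If $(u,y)\in\UU\times\YY$ and the order of $uy$ is prime to $5$, then
$(u,y)$ is full.
\label{pr:full}
\end{prop}

\begin{proof}
First observe that in a simple group of type $A_n$ or $D_n$ with
$n\geq7$, a root element and an element of order dividing $5$ always
lie in a common proper parabolic subgroup.  In type $A_n$, the second
element has an eigenspace of dimension at least $2$ on the natural
module, and this meets the hyperplane fixed by the first.  In type
$D_n$, the second element has either a totally singular eigenspace of
dimension at least $3$ or a fixed space of dimension at least $6$.  The
first fixes a subspace of codimension $2$, so the two have a common
singular eigenvector.

Suppose that $\Gamma$ lies in a proper parabolic subgroup.  Choose a
minimal one, and project to a Levi factor $L$.  The projection is a
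limit of conjugations, so it takes $y$ into $\YY$ and $u$ into
$\UU\cup\{1\}$.  The image of $u$ is not $1$, because the image of $uy$
has order prime to $5$.  We may thus assume that $\Gamma$ lies in $L$
and in no proper parabolic subgroup of $L$, and that $y\in T\subset L$.

Now $u$ is a root element of one simple factor of $L$.  The image of
$\Gamma$ in the adjoint group of any other factor would be cyclic, and
would lie in a Borel subgroup.  So there is no other factor.  By the
first paragraph, $L$ is not of type $A_7$ or $D_7$.  Each of the
remaining types $A_1,\dots,A_6,D_4,D_5,D_6,E_6,E_7$ is conjugate into
$E_7$, so some root $\alpha$ is orthogonal to all roots of $L$.  The
elements $y$ and $uy$ act on $\g_\alpha$ by the same scalar, which must
be $1$.  Thus $\alpha$ is a root of $C_G(y)$.  As $C_G(y)$ has type
$A_4A_4$, the fixed space of $y$ on the $L$-module $\g_1(\alpha)$ has
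dimension $6$.  Some primitive fifth root of unity therefore occurs as
an eigenvalue of $y$ on $\g_1(\alpha)$ with multiplicity at least $13$.
But $u-1$ has rank $12$ on $\g_1(\alpha)$.  So $uy$ has an eigenvalue
of order $5$, a contradiction.

Next suppose that $\Gamma$ lies in a proper closed connected subgroup.
By Liebeck and Seitz~\cite[Cor.~2]{ls}, a maximal such subgroup in
characteristic $2$ is parabolic or has one of the types
\[
A_8,\quad D_8,\quad A_1E_7,\quad A_2E_6,\quad A_4A_4,\quad G_2F_4.
\]
In each of these six groups, the elements of $\UU$ are the long root
elements of the simple factors~\cite{law}.  By the arguments just
given, $\Gamma$ lies in a proper parabolic subgroup of the group in
question.  So $\Gamma$ normalizes a nontrivial unipotent subgroup, and
by the Borel--Tits theorem~\cite{bt} it lies in a proper parabolic
subgroup of $G$.  This has been excluded.

Finally, let $D$ be the orbit $\Gamma e$.  Since $y$ and $uy$ have
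coprime orders, $\Gamma$ is generated by $\exp(D)$.  The groups
$\exp(kd)$ with $d\in D$ generate a closed connected subgroup
containing $\Gamma$, so they generate $G$.  The formula for $\exp$
shows that the span of $D$ is a subalgebra, and then that it is stable
under each $\exp(kd)$.  Hence it is $\g$.
\end{proof}

Now fix a base $\Delta$ of the root system.  Let $\gamma$ be the
highest root, and let $\beta$ be the unique simple root which is not
orthogonal to $\gamma$.  Let $S\subset T$ be the kernel of $\beta$.  It
is a maximal torus of the group of type $E_7$ whose roots are
orthogonal to $\beta$.  Write $U^\beta$ for the unipotent radical of
the standard parabolic subgroup with Levi roots $\pm\beta$.  Our main
geometric result is the following.

\begin{prop}
Let $t\in S$ have order prime to $5$.  Then
\begin{itemize}
\item there is a pair $(u,y)\in\UU\times\YY$ with $uy\in tU^\beta$;
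\item any two such pairs are conjugate in $G$;
\item for such a pair, $C_G(uy)$ has dimension $10$.
\end{itemize}
\label{pr:rigid}
\end{prop}

\section{Proof of Proposition~\ref{pr:rigid}}

We use coordinates adapted to a subgroup of type $A_4A_4$ containing
$T$.  This is a central product $\SL_5\circ\SL_5'$, in which the two
centres are identified.  Let $a_i$ $(i\in\Z/5\Z)$ and $f_0,\dots,f_4$
be the weights of the two natural modules, so that
$\ip{a_i}{a_j}=\ip{f_i}{f_j}=\delta_{ij}-1/5$.  The roots of $G$ are
\[
a_i-a_j,\qquad f_l-f_m,\qquad \pm(a_i+a_j+f_l),\qquad
\pm(a_i-f_l-f_m)\qquad(i\neq j,\ l\neq m).
\]
Put $\gamma_i=a_i+a_{i+1}+f_0$.  We choose the coordinates so that
$\gamma=\gamma_1$.

The {\em level} of a root is its inner product with
$\sum\gamma_i=5f_0$.  The roots of positive level are as follows, where
$l,m\neq0$.
\[
\begin{array}{c|ccccc}
\text{level}&1&2&3&4&5\\ \hline
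\text{roots}&-(a_i+a_j+f_l)&a_i-f_l-f_m&-a_i+f_0+f_l&a_i+a_j+f_0&f_0-f_l\\
\text{number}&40&30&20&10&4
\end{array}
\]
Among them, only the $20$ roots $-(a_i+a_{i+1}+f_l)$ have negative
inner product with some $\gamma_j$.  Let $K$ be the unipotent group
whose roots are the other $84$.  The roots orthogonal to every
$\gamma_j$ are the $f_l-f_m$ with $l,m\neq0$, and they define a
subgroup $\SL_4\subset\SL_5'$.  The common stabilizer of the five
points $\g_{\gamma_j}$ is therefore
\[
\hat K=K\rtimes(T\cdot\SL_4).
\]
(It is connected, because the subgroup of $W$ fixing every $\gamma_j$
is generated by reflections.)

Let $\pi\in\SL_5$ be the permutation matrix taking $a_i$ to $a_{i+1}$.
Let $d\in\SL_4$ be an element whose eigenvalues are the four primitive
fifth roots of unity; a particular one will be chosen in
\S\ref{ss:family}.  Put
\[
y_0=\pi d.
\]
This element has order $5$.  Since $\pi$ acts freely on the $220$ roots
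outside $\SL_5'$, its fixed space on $\g$ has dimension $44+4=48$.  So
$y_0\in\YY$.  Write $H=C_G(y_0)$.

\subsection{Pentagons}

We need one more piece of the root geometry.  A Levi subgroup of type
$D_7$ defines a grading of $\g$ in degrees $-2,\dots,2$, with pieces of
dimension $14,64,92,64,14$.  A {\em symp} is a conjugate of the piece
$Y$ of degree $2$.  This is a nondegenerate quadratic space.  Its
points are spanned by the singular vectors, and two of them are
collinear if they are perpendicular and symplectic otherwise.  Each
symplectic pair lies in a unique symp.  For a point $V\not\subset Y$
there are three possibilities, according to the lowest degree in which
$V$ has a nonzero component.
\begin{itemize}
\item In degree $1$, that component is a pure spinor.  The points of
$Y$ collinear with $V$ are those of the corresponding maximal totally
singular subspace.
\item In degree $0$, the points of $Y$ collinear with $V$ form a line,
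and those symplectic to $V$ are perpendicular to this line.
\item In negative degree, no point of $Y$ is collinear with $V$.
\end{itemize}

\begin{lem}
Let $V_0,\dots,V_4$ be points, indexed modulo $5$, such that each pair
$V_i,V_{i+1}$ is collinear and each pair $V_i,V_{i+2}$ is symplectic.
If they do not lie in one symp, then $(V_i)$ is conjugate to
$(\g_{\gamma_i})$.
\label{le:pent}
\end{lem}

\begin{proof}
In a $T$-stable symp, all symplectic pairs of roots have the same sum.
As $\gamma_0+\gamma_2\neq\gamma_1+\gamma_3$, the points $\g_{\gamma_i}$
satisfy the hypotheses.  So it is enough to prove that all such
quintuples are conjugate.

Let $Y$ be the symp through $V_0$ and $V_3$.  By the list above, a
point collinear with two non-collinear points of $Y$ lies in $Y$.  Thus
$V_4\subset Y$, and if one of $V_1,V_2$ lay in $Y$ then so would the
other.  So neither does.  The list now shows that $V_1$ and $V_2$ both
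have lowest degree $1$.  Let $M_1,M_2\subset Y$ be the associated
subspaces.  Of the points $V_0,V_3,V_4$, the space $M_1$ contains only
$V_0$, and $M_2$ contains only $V_3$.

Choose a maximal torus which stabilizes $Y$, $V_1$ and the line
$V_1+V_2$.  Both roots of this line have degree $1$, since
$M_1\neq M_2$.  After conjugating the torus by an element of the root
subgroup attached to their difference, we may assume that it also
stabilizes $V_2$.  Then $V_1$ and $V_2$ correspond to adjacent weights
of the half-spin module.  It follows that $(Y,V_1,V_2)$ is unique up to
conjugacy, and that $I=M_1\cap M_2$ has dimension $5$.  It follows too
that every element of $\SO(Y)$ preserving $M_1$ and $M_2$ is induced by
an element of $G$ which fixes $V_1$ and $V_2$.

Write $V_i=kv_i$.  In the four-dimensional space
$I^\perp/I=(M_1+M_2)/I$, the orthogonal complement of $v_0$ and $v_3$
is a hyperbolic plane.  Its singular vectors lie in $M_1/I$ or $M_2/I$.
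Hence $v_4\notin I^\perp$.  We can therefore choose a basis
$r_1,\dots,r_5$ of $I$ in which only $r_1$ fails to be perpendicular to
$v_4$.  We can also choose $m_1\in M_1\setminus I$ perpendicular to
$v_3,v_4$, and $m_2\in M_2\setminus I$ perpendicular to $v_0,v_4$.  The
ten vectors $r_1,\dots,r_5,m_1,m_2,v_0,v_3,v_4$ are independent and
singular.  The only non-perpendicular pairs among them are
$\{v_0,v_3\}$, $\{m_1,m_2\}$ and $\{r_1,v_4\}$.  By Witt's theorem, any
two choices of $(V_0,V_3,V_4)$ are related by an isometry preserving
$M_1$ and $M_2$.  This isometry lies in $\SO(Y)$, because it preserves
a maximal totally singular subspace.
\end{proof}

\begin{lem}
Let $\Sigma$ be the variety of points $V$ such that $y_0V$ is distinct
from $V$ and collinear with it.  Then $\Sigma$ is the union of an
$H$-orbit of dimension $28$ and a subset of dimension at most $27$.
\label{le:sigma}
\end{lem}

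\begin{proof}
For $V\in\Sigma$, put $V_i=y_0^iV=kv_i$.  The pairs $V_{i-1},V_{i+1}$
all have the same type.  They are not opposite, as both points are
collinear with $V_i$.  Nor are they special (compare \cite{ci}).  For
in that case each $[v_{i-1},v_{i+1}]$ would span $V_i$, and the two
sides of the Jacobi identity $[[v_0,v_2],v_3]=[[v_0,v_3],v_2]$ would
span $V_2$ and $V_3$.  Three cases remain.

We will use the fact that the fixed points of $y_0$ on a flag variety
$G/P$ form finitely many $H$-orbits.  Each is a flag variety of $H$, of
dimension $20-n$, where $n$ is the number of positive roots of the
centralizer of $y_0$ in the corresponding Levi subgroup.

{\em The $V_i$ are pairwise collinear.}  Their span is $y_0$-stable,
has dimension at most $5$, and has parabolic stabilizer.  So these $V$
form a set of dimension at most $20+4$.

{\em The pairs are symplectic and the $V_i$ lie in a symp.}  The symp
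is $y_0$-stable.  Write the roots of its Levi subgroup as
$\pm\epsilon_i\pm\epsilon_j$ with $1\leq i<j\leq7$.  Evaluation at
$y_0$ is given by assigning to each $\epsilon_i$ a value in $\Z/5\Z$.
Up to sign there are only three values, so at least $3+1+1$ of the
pairs $\{i,j\}$ have values which agree up to sign.  Thus $n\geq5$.
The points of a symp form a quadric of dimension $12$, so these $V$
form a set of dimension at most $15+12$.

{\em The pairs are symplectic and the $V_i$ lie in no symp.}  By
Lemma~\ref{le:pent}, the pair $(y_0,V)$ is conjugate to
$(y,\g_{\gamma_0})$ for some $y\in\pi\hat K$.  As $K$ is a $2$-group,
we can conjugate $y$ by $K$ into $\pi T\cdot\SL_4$.  The elements of
$\pi(T\cap\SL_5)$ are all conjugate under $T\cap\SL_5$, and this torus
contains the centre of $\SL_5'$.  So we can arrange that $y=\pi d'$,
with $d'\in\SL_4$ of order dividing $5$.  Up to conjugacy there are
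finitely many $d'$, so this case gives finitely many $H$-orbits.

The stabilizer of $V$ in $H$ is isomorphic to the centralizer of $y$ in
$\hat K$.  Let $n_\zeta$ be the multiplicity of $\zeta$ as an
eigenvalue of $d'$.  Since $\pi$ acts freely on the $80$ roots of $K$
of level less than $5$, this centralizer has dimension
\[
16+n_1+\sum_\zeta n_\zeta^2\geq20.
\]
Equality holds exactly when $d'$ is conjugate to $d$.  So one orbit has
dimension $28$, and the others are smaller.
\end{proof}

\subsection{A family of pairs}
\label{ss:family}

Let $P$ be the stabilizer of $\g_\gamma$, and let $L\supset T$ be its
Levi subgroup.  The roots of $L$ are those orthogonal to
$\gamma=a_1+a_2+f_0$.  They have the base
\begin{equation}
\rho=-(a_2+a_3+f_1),\quad f_1-f_2,\quad f_2-f_3,\quad f_3-f_4,\quad
a_2-a_1,\quad a_3-a_4,\quad a_4-a_5,
\label{eq:base}
\end{equation}
in which $\rho$ is the branch node.  Let $B$ be the corresponding Borel
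subgroup of $L$.  We do not assume any relation between this base and
$\Delta$.

We name some abelian unipotent subgroups of $L$.  Let $A$ be the group
whose roots are the $27$ roots $\alpha$ of $L$ with
$\ip{\alpha}{\gamma_2}=1$.  It fixes $e_{\gamma_1}$ and
$e_{\gamma_2}$.  Let $A_0$ be the group with roots $a_2-a_1$,
$a_3-a_4$, $a_3-a_5$.  For $i\in\{1,2\}$ and $j\in\{3,4,5\}$, let
$R_{ij}$ be the group with roots $-(a_i+a_j+f_l)$, $l\neq0$.  Then $A$
contains $A_0$, $R_{14}$, $R_{15}$ and the element $p=x_{-\rho}(1)$.

For $\lambda\in k^*$, let $u_\lambda\in\SL_5$ be the monomial matrix
which sends the first basis vector to $\lambda$ times the third, sends
the third to $\lambda^{-1}$ times the first, and fixes the others.  In
characteristic $2$ this is a transvection, so $u_\lambda\in\UU$.  It
interchanges the roots $\gamma_1$ and $\gamma_2$.  The monomial matrix
$u_\lambda\pi$ induces the permutation $(1\,2)(3\,4\,5)$, which is the
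product of the reflections in the last three roots of \eqref{eq:base}.
It lies in $L$, and acts on $\g_\gamma$ by $\lambda^{-1}$.

The first four roots of \eqref{eq:base} define a third copy of $\SL_5$.
In it, index rows and columns by $0,\dots,4$.  Then $\SL_4$ is the
lower right block, $p=1+E_{10}$, and $R_{23}$ consists of the matrices
$1+\sum_{j\geq1}c_jE_{0j}$.  We now take
\[
d=\begin{pmatrix}1&1&1&1\\1&0&0&0\\0&1&0&0\\0&0&1&0\end{pmatrix}\in\SL_4,
\qquad r_0=1+\sum_{j\geq1}E_{0j}\in R_{23}.
\]
The last four rows of $pdr_0$ form the matrix $(1_4\ 0)$.  So
$R_{23}\,pdr_0$ is the set of companion matrices in this $\SL_5$.
Consequently, for fixed $\lambda$, the elements
\begin{equation}
\sigma=r\,p\,d\,r_0\cdot x\,u_\lambda\pi\qquad(r\in R_{23},\ x\in A_0)
\label{eq:sigma}
\end{equation}
form the set $\prod_\alpha x_\alpha(k)\,n_\alpha$.  Here $\alpha$ runs
through \eqref{eq:base} in order, and the $n_\alpha\in L$ are suitable
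representatives of the simple reflections.  Steinberg
proved~\cite[Thms.~1.4 and 7.9]{st} that in a simply connected
semisimple group such a set maps bijectively onto the set of semisimple
classes.  Apply this to the derived group of $L$, after removing a
central factor, and let $\lambda$ vary.  We find that for each $t\in T$
there is exactly one element \eqref{eq:sigma} whose semisimple part is
conjugate in $L$ to $t$.  Call it $\sigma(t)$, and let $N$ be the
variety of all the elements \eqref{eq:sigma}.

We say that $t\in S$ is {\em separating} if distinct weights of $S$ on
$\g$ take distinct values at $t$.  In that case $\pm\beta$ are the only
roots trivial on $t$, and every element of $tx_\beta(b)U^\beta$ is
conjugate to $tx_\beta(b)$.

\begin{lem}
There is a morphism $N\times k\to\UU\times\YY$, written
$(\sigma,c)\mapsto(u,y)$, with the following properties.  Let $t\in S$
and $\sigma=\sigma(t)$.
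\begin{itemize}
\item For some $c$, the product $uy$ is conjugate to an element of
$tU^\beta$.
\item If $t$ is separating, this $c$ is unique.  Moreover, if
$u=\exp(e)$, then $e$ is not orthogonal to the $\gamma(t)$-eigenspace
of $uy$ on $\g$.
\end{itemize}
\label{le:family}
\end{lem}

\begin{proof}
{\em Step 1: a conjugate of $\sigma$.}  Let $U_1$ be the subgroup of
$L$ whose roots are those of positive level.  On roots of $L$ the level
is the coefficient of $\rho$.  So $U_1\subset B$, and $U_1$ is
normalized by $d$ and by $\eta=xu_\lambda\pi$.  The table of roots
gives
\[
U_1=R_{23}\cdot(K\cap L)\cdot R_{15}.
\]
Accordingly write $\eta^{-1}r_0\eta r=r_1\kappa r_2$.  Then
$r^{-1}\sigma r=pd\eta\,r_1\kappa r_2$.  Conjugation by $u_\lambda\pi$
takes $R_{23}$ to $R_{14}$, and $R_{14}$ is normalized by $x$ and $d$.
Hence $d\eta r_1=r_3d\eta$ with $r_3\in R_{14}$.  Since $d$ commutes
with $x$ and $u_\lambda$, we obtain
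\[
\sigma':=r_2r^{-1}\sigma rr_2^{-1}=m\,u_\lambda\,y_0\,\kappa,
\qquad m=r_2pr_3x\in A,\quad\kappa\in K\cap L.
\]
Like $\sigma$, the element $\sigma'$ lies in $Bw_cB$, where $w_c$ is a
Coxeter element of $L$.

{\em Step 2: the element $y$.}  The group $K^+=K\cap R_u(P)$ is normal
in $K$ and is normalized by $d$.  We claim that there is an $h\in K$
with
\[
(y_0^{-1}hy_0)h^{-1}\in\kappa K^+.
\]
Filter $K$ by level.  This is a central series, and each quotient is a
vector space $E$ on which $y_0$ acts linearly.  Let $E^+$ be the
subspace coming from $K^+$.  Every root of $K$ has positive inner
product with some $\gamma_i$, so the $y_0$-translates of $E^+$ span
$E$.  Thus $E=(y_0^{-1}-1)E+E^+$, and we can solve for $h$ one level at
a time.  If we fix linear sections of the surjections
$E\oplus E^+\to E$, then $h$ is a polynomial function of $\kappa$.  Put
\[
y=hy_0h^{-1}\in\YY\cap y_0\kappa R_u(P).
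\]

{\em Step 3: the element $u$.}  Write $u_\lambda=\exp(e_\lambda)$ and
$z=u_\lambda e_\gamma-e_\gamma$.  The pair $e_\lambda,e_\gamma$ is
special and $z=[e_\lambda,e_\gamma]$.  So $z$ is a root vector
collinear with $e_\lambda$.  It lies in
$\g_{\gamma_1}+\g_{\gamma_2}$, has a nonzero component in
$\g_{\gamma_2}$, and is fixed by $m$.  Put
\[
u=\exp(me_\lambda+cz)=\exp(cz)\,mu_\lambda m^{-1}\in\UU.
\]
Then $ue_\gamma=e_\gamma+z$.  Both $\exp(cz)$ and
$u_\lambda m^{-1}u_\lambda$ lie in $R_u(P)$, so
\[
uy=\exp(cz)\cdot m\cdot(u_\lambda m^{-1}u_\lambda)\cdot u_\lambda y
\in\sigma'R_u(P).
\]

{\em Step 4: the choice of $c$.}  Let $\sigma=\sigma(t)$ with $t\in S$.
Let $U$ be the maximal unipotent subgroup defined by $\Delta$; it
contains $R_u(P)$.  Choose $g\in L$ with
$g\sigma'g^{-1}\in t(U\cap L)$.  For $v\in\g_1(\gamma)+\g_\gamma$, let
$\phi(v)$ be the coefficient of $e_\beta$ in $gv$.  Then
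\[
g\,uy\,g^{-1}\in t\,x_\beta(b+c\phi(z))\,U^\beta
\]
for some $b$ independent of $c$.  The assertions about $c$ will follow
once we show that $\phi(z)\neq0$.

With respect to $\Delta$, the root $\beta$ is the lowest weight of the
$L$-module $\g_1(\gamma)$.  So the Borel subgroup
$B'=g^{-1}T(U\cap L)g$ of $L$ stabilizes $k\phi$.  Moreover
$\sigma'\in B'$ fixes $\phi$, since $\beta(t)=1$.

We claim that $B'$ is opposite to $B$.  This is the argument used for
Coxeter orbits in \cite{lu}.  If $B'$ is $B$-conjugate to $wBw^{-1}$,
then $BwB\subset Bw_cB\cdot BwB$.  Multiplication by $Bs_\alpha B$
takes a cell $Bw'B$ to $Bs_\alpha w'B$, together with $Bw'B$ itself
when $s_\alpha w'<w'$.  No nonempty subword of $w_c$ is trivial.  Hence
$s_\alpha w<w$ for every simple root $\alpha$, which proves the claim.

It follows that $\phi$ does not vanish on the highest weight vector of
$\g_1(\gamma)$ for $B$.  That vector lies in the part of highest level,
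\[
M=\bigoplus_{l\neq0}\g_{f_0-f_l}.
\]
Now $\kappa$, $\pi$ and $u_\lambda$ act trivially on $M$.  Also
$(m-1)M\subset\g_{\gamma_2}$, because the roots of $A$ and of $M$ all
have inner product $1$ with $\gamma_2$.  Thus
$\sigma'v\in dv+\g_{\gamma_2}$ for $v\in M$.  If $\phi(z)$ were zero,
then $\phi$ would vanish on $\g_{\gamma_2}$, and $\phi|_M$ would be a
nonzero functional fixed by $d$.  But $1$ is not an eigenvalue of $d$
on $M$.  So $\phi(z)\neq0$.

Finally let $t$ be separating, and let $c$ be the value just found.
The group $U^\beta$ fixes $e_{\gamma-\beta}$, so
$v=g^{-1}e_{\gamma-\beta}$ lies in the $\gamma(t)$-eigenspace of $uy$.
It is collinear with $e_\gamma$, and $[v,z]\neq0$ because
$\phi(z)\neq0$.  Write $u=\exp(e)$.  Then $(e,e_\gamma)=0$ and
$[e,e_\gamma]=z$, so \eqref{eq:line} gives
\[
[v,z]=(\exp(v)-1)(\exp(e_\gamma)-1)e=(v,e)e_\gamma.
\]
Hence $(v,e)\neq0$.
\end{proof}

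\subsection{Uniqueness for general $t$}

Let $\Psi$ be the set of the $56$ roots $\alpha$ with
$\ip{\alpha}{\beta}=1$.  It contains $\gamma$.  For $\alpha\in\Psi$,
the line
\[
\ell_\alpha=\g_\alpha+\g_{\alpha-\beta}
\]
is a weight space of $S$.  Let $W_7\subset W$ be the stabilizer of
$\beta$, and let $W_6\subset W_7$ be the stabilizer of $\gamma$.  These
are Weyl groups of types $E_7$ and $E_6$, and $W_7$ is transitive on
$\Psi$.  For $t\in S$, put $X_t=\mu^{-1}(t)$.

The set of $t$ for which $X_t$ contains a pair that is not full is
constructible.  By Proposition~\ref{pr:full} it avoids the dense set of
elements of order prime to $5$.  So there is a dense open $W_7$-stable
subset $S^\circ\subset S$ such that every $t\in S^\circ$ is separating
and $X_t$ consists of full pairs.  We will shrink $S^\circ$ as needed.

For $t\in S^\circ$, we say that a pair $(\exp(e),y)\in X_t$ {\em sees}
$\alpha\in\Psi$ if $(e,\ell_\alpha)\neq0$.  This depends only on the
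$C_G(t)$-orbit of the pair.

\begin{lem}
For general $t\in S$, each $\alpha\in\Psi$ is seen by exactly one
$C_G(t)$-orbit in $X_t$.
\label{le:sees}
\end{lem}

\begin{proof}
By symmetry we may take $\alpha=\gamma$.  Let $\NN$ be the set of pairs
$(u,\ell)$, with $u=\exp(e)\in\UU$ and $\ell$ a line, such that
$(e,\ell)\neq0$ and $(uy_0,\ell)$ is conjugate to $(t,\ell_\gamma)$ for
some $t\in S^\circ$.  Here $t$ is determined up to $W_6$.  The
$H$-orbits in $\NN$ lying over $W_6t$ correspond to the $C_G(t)$-orbits
in $X_t$ which see $\gamma$.  The group $H$ acts on $\NN$ with trivial
stabilizers.  Hence an $H$-stable constructible subset of $\NN$ with
dense image in $S^\circ/W_6$ has dimension at least $48+7=55$.

Let $\Omega$ be the variety of flags $V\subset\ell$, with $V\in\Sigma$
and $\ell$ a line.  By Lemma~\ref{le:sigma}, $\Omega$ has dimension
$28+27=55$, and it has only one irreducible component of that
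dimension.

Given $(u,\ell)\in\NN$, let $V=\ell\cap e^\perp$.  Since $uy_0$ acts on
$\ell$ as a scalar, we have $y_0V=uV$.  This point differs from $V$,
because $(u,y_0)$ is full.  So $ke$ and $V$ form a special pair, and
$uV$ is collinear with $V$.  Thus $V\in\Sigma$, and we have defined a
map $\NN\to\Omega$.

This map is injective.  Suppose that $u$ and $u'$ give the same flag,
and choose $v\in\ell\setminus V$.  Then $v$ is opposite to $e$, and the
group $\SL_2$ generated by $\exp(kv)$ and $\exp(ke)$ is also generated
by the root subgroups of the two points $kv$ and $u(kv)=y_0(kv)$.  The
same holds for $u'$.  So $u$ and $u'$ lie in the same $\SL_2$, and both
interchange these two root subgroups.  Therefore $u'u$ lies in the
diagonal torus, and its eigenvalues on $\ell$ are $\nu^2$ and $\nu$,
where $\nu$ is a diagonal entry.  But $u'u=(u'y_0)(uy_0)^{-1}$ acts on
$\ell$ as a scalar.  So $\nu=1$ and $u=u'$.

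For each $t\in S^\circ$, Lemma~\ref{le:family} provides an $H$-orbit in
$\NN$ over $W_6t$.  It depends only on $\sigma(t)$ and $\gamma(t)$, and
so only on $W_6t$.  The union $\NN_0$ of these orbits is constructible
and has dimension at least $55$.  Now $\Omega$ cannot contain two
disjoint constructible subsets of dimension $55$.  So
$\NN\setminus\NN_0$ has dimension less than $55$, and its image in
$S^\circ/W_6$ is not dense.
\end{proof}

\begin{lem}
For general $t\in S$, the set $X_t$ is a single $C_G(t)$-orbit.
\label{le:general}
\end{lem}

\begin{proof}
We first show that the set of roots seen by a pair
$(\exp(e),y)\in X_t$ is never contained in a set of the form
$\{\alpha,\beta-\alpha\}$.  Suppose that it is.  The $C_G(t)$-orbit of
the point $\g_\beta$ is a projective curve, so it meets $e^\perp$.  We
may therefore assume that $(e,e_\beta)=0$.  Put $z=[e,e_\beta]$.  If
$z=0$, then $\exp(e)$ and $t$ both stabilize $\g_\beta$, which
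contradicts fullness.  Otherwise $ke_\beta+kz$ is a line stable under
$\exp(e)$.  It contains the component $z_1$ of $z$ in $\g_1(\beta)$,
and by assumption $z_1\in\g_\alpha+\g_{\beta-\alpha}$.  These two root
spaces form a special pair, so the root vector $z_1$ lies in one of
them.  Hence the line is also stable under $t$.  This again contradicts
fullness.

Call two elements of $\Psi$ equivalent if they are seen by the same
orbit.  By Lemma~\ref{le:sees} this is an equivalence relation.  After
shrinking $S^\circ$ it is independent of $t$, and then it is
$W_7$-invariant.  The orbits of $W_6$ on $\Psi$ are $\{\gamma\}$,
$\{\beta-\gamma\}$ and two orbits of size $27$.  By the previous
paragraph, the class of $\gamma$ contains an orbit of size $27$.  So it
has size $28$ or $56$.  Size $28$ is impossible, because the only
subgroup of index $2$ in $W_7$ contains no reflection.  Thus one orbit
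sees all of $\Psi$.  Every orbit sees some root, so there is no other.
\end{proof}

\subsection{Specialization}

Now let $t\in S$ be any element of order prime to $5$.  By
Lemma~\ref{le:family} there is a pair $(u,y)$ with $uy\in tU^\beta$,
and by Proposition~\ref{pr:full} every such pair is full.

Let $\WW$ be the scheme of full pairs with product in $SU^\beta$.
Since $\mu$ is smooth at full pairs, the natural map $\WW\to S$ is
smooth.  Suppose that two points $w_1,w_2\in\WW$ above $t$ are not
conjugate.  Neither pair lies in a proper parabolic subgroup, so their
orbits in $G\times G$ are closed~\cite{rich}.  Hence there is a
conjugation-invariant regular function $F$ on $G\times G$ with
$F(w_1)\neq F(w_2)$.  The set
\[
\{(w,w')\in\WW\times_S\WW:\ F(w)\neq F(w')\}
\]
is open and nonempty, and it is smooth over $S$.  So its image in $S$
is dense.  But for general $t'\in S$ every element of $t'U^\beta$ is
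conjugate to $t'$, and then Lemma~\ref{le:general} shows that all
points of $\WW$ above $t'$ are conjugate.  This is a contradiction.

It remains to find the dimension of $C_G(uy)$.  The coset $tU^\beta$
has dimension $119$ and is normalized by a parabolic subgroup of
codimension $119$.  So the class of $uy$ has dimension at most $238$,
and $\dim C_G(uy)\geq10$.  On the other hand, $C_G(uy)$ acts with
trivial stabilizers on $\mu^{-1}(uy)$, which by smoothness has
dimension $58+200-248=10$.  Proposition~\ref{pr:rigid} is proved.

\section{Galois realizations}

A triple $(C_1,C_2,C_3)$ of conjugacy classes in a finite group is
{\em rigid} if the triples $(g_1,g_2,g_3)\in C_1\times C_2\times C_3$
with product $1$ form a single orbit under conjugation, and each of
them generates the group.  A class is {\em rational} if it is stable
under $g\mapsto g^j$ for all $j$ prime to the order of $g$.  We will
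use the criterion of Belyi, Fried, Matzat and Thompson in the following
form.

\begin{thm}
Let $\Gamma$ be a finite group with trivial centre, and let
$(C_1,C_2,C_3)$ be a rigid triple of rational classes.  Then there is a
unique regular $\Gamma$-cover of $\mathbb{P}^1_\Q$ which is unramified
outside $0,1,\infty$ and whose inertia groups at these points are
generated by elements of $C_1,C_2,C_3$ respectively.
\label{th:rigidity}
\end{thm}

\begin{proof}
See \cite[Thm.~8.1.1]{serre:topics}.
\end{proof}

To identify the group generated by our triple, we use theorems of
Fischer and Timmesfeld.

\begin{thm}
Let $\Gamma$ be a finite group with no nontrivial solvable normal
subgroup, and with $\Gamma'=\Gamma''$.  Suppose that $\Gamma$ is
generated by a conjugacy class of involutions, that a product of two
members of the class has order at most $4$, and that the square of any
such product of order $4$ lies in the class.
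\begin{itemize}
\item If no product has order $4$, then $\Gamma$ is a symmetric group,
a symplectic or orthogonal group over $\F_2$, a projective unitary
group over $\F_4$, a projective orthogonal group over $\F_3$, or one of
$Fi_{22},Fi_{23},Fi_{24}$.  Apart from the last three cases, the class
consists of transpositions, transvections or reflections.
\item Otherwise $\Gamma$ is one of $\SL_n(2)$, $\Sp_{2n}(2)$,
$\Omega^\pm_{2n}(2)$, $G_2(2)'$, ${}^3D_4(2)$, $F_4(2)$, $E_6(2)$,
${}^2E_6(2)$, $E_7(2)$, $E_8(2)$.
\end{itemize}
\label{th:ft}
\end{thm}

\begin{proof}
See \cite{fi} for the first part and \cite{ti} for the second.
\end{proof}

We now choose the third class.  Let $\zeta\in k$ have order $19$, and
let $t\in S$ be the value at $\zeta$ of the sum of the positive coroots
of the system $E_7$ orthogonal to $\beta$.  The roots of $E_7$ have
height at most $17$ in absolute value, so none of them is trivial on
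$t$.  Under the principal $\SL_2$ of $E_7$, the $56$-dimensional
character is the sum of the irreducible characters of highest weights
$27$, $17$ and $9$.  So exactly two roots in $\Psi$ are trivial on $t$,
those of weight $\pm19$.  Hence $C_G(t)$ is a Levi subgroup of type
$A_2$, of dimension $14$.  Let $\CC$ be the class of
\[
t\,x_\beta(1).
\]
Its elements have order $38$.  It is the only class with semisimple
part $t$ and with centralizer of dimension $10$.

The Coxeter number of $E_7$ is $18$, so Kac coordinates show that the
elements of order $19$ in $S$ which are regular in $E_7$ form a single
$W_7$-orbit.  Thus
\begin{equation}
t^j\in W_7t\qquad\text{for all $j$ prime to $19$.}
\label{eq:powers}
\end{equation}
It follows that $\CC$ is stable under Frobenius and under powers prime
to $38$.  The classes $\UU$ and $\YY$ have the corresponding
properties.  All three classes have connected centralizers; for $\CC$
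this holds because $C_G(t)$ is of type $A$ and has connected centre.
By Lang's theorem, each of them meets $E_8(2)=G(\F_2)$ in a single
conjugacy class, and this class is rational.

\begin{prop}
The classes $\UU$, $\YY$ and $\CC$ cut out a rigid triple of rational
classes in $E_8(2)$.
\label{pr:finite}
\end{prop}

\begin{proof}
By Propositions~\ref{pr:full} and \ref{pr:rigid}, the pairs
$(u,y)\in\UU\times\YY$ with $uy\in\CC=\CC^{-1}$ form a single $G$-orbit
with trivial stabilizers.  By Lang's theorem this orbit has
$\F_2$-points, and they form a single $E_8(2)$-orbit.  Let $(u,y)$ be
one of them.  It remains to show that $\Gamma=\langle u,y\rangle$ is
all of $E_8(2)$.

Write $u=\exp(e)$ and $D=\Gamma e$.  The set $D$ spans $\g$ and
consists of $\F_2$-rational vectors.  If $f,f'$ are $\F_2$-rational
root vectors, then $\exp(f)\exp(f')$ has order $3$ when they are
opposite, since then $(f,f')=1$.  It has order $4$ when they are
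special, and order at most $2$ otherwise.  The five elements
$y^iuy^{-i}$ generate the normal closure of $u$, which is $\Gamma$.

Any quotient of $\Gamma$ of order prime to $19$ has order at most $2$.
Indeed, in such a quotient $s=uy$ satisfies $s^2=1$.  So
$y^2=u\cdot sus^{-1}$ has order at most $4$, and $y=1$.  In particular
this applies to $\Gamma/\Gamma''$, because $\Gamma'$ has index at most
$2$ and is generated by elements of order at most $4$.  Hence
$\Gamma'=\Gamma''\neq1$.  It follows that the quotient $\bar\Gamma$ of
$\Gamma$ by its solvable radical has order divisible by $19$.

Suppose that $D$ contains no special pair.  Then $\bar\Gamma$ is in the
first list of Theorem~\ref{th:ft}.  The three Fischer groups have order
prime to $19$.  A symmetric group of order divisible by $19$ cannot be
generated by five transpositions.  A classical group in the list whose
order is divisible by $19$ has a natural module of dimension at least
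$9$, so it cannot be generated by five transvections or reflections.
This is a contradiction.

So $D$ contains a special pair $f,f'$.  For any such pair, $z=[f,f']$
satisfies $\exp(z)\in\Gamma$.  As $D$ spans $\g$, some $f''\in D$ is
opposite to $z$.  Then $\exp(z)$ and $\exp(f'')$ have a product of
order $3$, so they are conjugate in $\Gamma$.  Thus $z\in D$.  We also
have $f+z=\exp(f')f\in D$.

We claim that $\g$ is an irreducible $k\Gamma$-module.  Since
$D=\Gamma z$ spans $\g$, a nonzero submodule contains a vector $v$ with
$(z,v)\neq0$.  By \eqref{eq:line} it contains $(z,v)f+(f,v)z$.
Applying $\exp(f')-1$, we see that it contains $z$, and hence all of
$D$.  This proves the claim.

Next, $\Gamma$ has no nontrivial elementary abelian normal subgroup
$E$.  By irreducibility such an $E$ would have odd order.  It would not
be central, so every element of $\exp(D)$ would act nontrivially on it.
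The involutions $\exp(f)$, $\exp(z)$ and $\exp(f+z)$ form a four-group
with $1$, so two of them, say $u_1$ and $u_2$, would invert a common
element $a\neq1$ of $E$.  Then $u_1\cdot au_2a^{-1}=u_1u_2a^{-2}$ would
have order at least $6$, which is impossible.

Thus $\Gamma$ is in the second list of Theorem~\ref{th:ft}.  The order
of $2$ modulo $19$ is $18$.  So a classical group in that list whose
order is divisible by $19$ has a natural module of dimension at least
$18$.  Its order is then divisible by $257$, which does not divide
$|E_8(2)|$.  The exceptional groups in the list with order divisible by
$19$ are ${}^2E_6(2)$, $E_7(2)$ and $E_8(2)$.  In characteristic $2$,
the irreducible modules of dimension at most $248$ have dimension $1$,
$27$ or $78$ in type $E_6$, and $1$, $56$ or $132$ in type
$E_7$~\cite{lub}.  As $\g$ is irreducible, $\Gamma=E_8(2)$.
\end{proof}

The main theorem follows by lifting this triple.

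\begin{thm}
There is a Galois extension of $\Q(X)$ with group $E_8(\Z_2)$ which is
regular over $\Q$ and unramified outside $X=0,1,\infty$.  Its
subextension with group $E_8(2)$ has ramification indices $2$, $5$ and
$38$.
\label{th:main}
\end{thm}

\begin{proof}
Put $G_m=E_8(\Z/2^m\Z)$.  The kernel of $G_{m+1}\to G_m$ is the
$E_8(2)$-module $\g_0=\g(\F_2)$, which is irreducible.  In particular
each $G_m$ has trivial centre.  Let $(g_1,g_2,g_3)$ be a triple in
$E_8(2)$ with product $1$ and with entries in $\UU$, $\YY$, $\CC$.

We first lift each $g_i$ to an element $\tilde g_i\in E_8(\Z_2)$.
Recall that an element of odd order has a lift of the same order,
unique up to conjugacy.  Let $\tilde g_1$ be a conjugate of
$x_\beta(1)$, and let $\tilde g_2$ have order $5$.  For $g_3$, lift the
semisimple part to an element of order $19$.  Its centralizer is a
reductive group over $\Z_2$ with root system $A_2$.  The unipotent part
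of $g_3$ lies in the highest root subgroup of an $\F_2$-rational Borel
subgroup of this centralizer.  Lift the Borel subgroup to $\Z_2$, and
lift the unipotent part inside its highest root subgroup.  Let
$\tilde g_3$ be the product of the two lifts.

The fixed spaces of $g_1,g_2,g_3$ on $\g$ have dimensions $190$, $48$
and $10$.  These are also the dimensions of both fibres of the
centralizer scheme $Z_i$ of $\tilde g_i$.  So the special fibre of
$Z_i$ is smooth and connected, and it coincides with the special fibre
of the closure of the generic fibre.  Hence $Z_i$ is smooth over
$\Z_2$.

Over a finite unramified extension of $\Z_2$, the element $\tilde g_3$
is conjugate to $[t]x_\beta(1)$, where $[t]$ is the Teichm\"uller lift.
By \eqref{eq:powers} it is conjugate there to $\tilde g_3^{\,j}$ for
every $j$ prime to $38$.  Likewise $\tilde g_1$ is conjugate to its odd
powers, and $\tilde g_2$ to its nontrivial powers.  In each case the
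scheme of conjugating elements is a $Z_i$-torsor, and it has a
$\Z_2$-point by Lang's theorem and Hensel's lemma.  So the class
$C_{i,m}$ of $\tilde g_i$ in $G_m$ is rational.

We prove by induction on $m$ that the triples in
$C_{1,m}\times C_{2,m}\times C_{3,m}$ with product $1$ form a single
orbit.  The case $m=1$ is Proposition~\ref{pr:finite}.  Consider the
complex
\[
0\to\g_0\to\bigoplus_{i=1}^3(1-g_i)\g_0
\xrightarrow{\ \partial\ }\g_0\to0,
\]
where the first map is $v\mapsto((1-g_i)v)_i$ and
$\partial(v_1,v_2,v_3)=v_1+g_1v_2+g_1g_2v_3$.  Since $\g_0$ is
self-dual and has no invariants, the first map is injective and
$\partial$ is surjective.  The middle term has dimension
$58+200+238=2\cdot248$, so the complex is exact.

Fix a triple with product $1$ in $G_m$ which lifts $(g_i)$.  As $Z_i$
is smooth, the lifts of its $i$th entry to $C_{i,m+1}$ are conjugate
under $\g_0$.  They therefore form a torsor under $(1-g_i)\g_0$.
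Changing the three lifts by $(v_1,v_2,v_3)$ changes their product by
$\partial(v_1,v_2,v_3)$.  By exactness, there are lifts with product
$1$, and they are all conjugate under $\g_0$.  This completes the
induction.

The subgroup of $G_m$ generated by such a triple maps onto $E_8(2)$.
It contains a conjugate of $x_\beta(2^j)$ for every $j$, so it has
nonzero image in each layer $\g_0$ of the congruence filtration.  As
$\g_0$ is irreducible, the subgroup is $G_m$.

Theorem~\ref{th:rigidity} now gives a regular $G_m$-cover of
$\mathbb{P}^1_\Q$ for each $m$.  By uniqueness these covers form a
tower, and the union of their function fields is the required
extension.
\end{proof}

\begin{cor}
The groups $E_8(2)$, $E_8(\Z/2^m\Z)$ for all $m\geq1$, and $E_8(\Z_2)$
are Galois groups over $\Q$.
\end{cor}

\begin{proof}
Specialize the extension of Theorem~\ref{th:main} at a rational number
other than $0$ and $1$.  The Galois group is a closed subgroup of
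$E_8(\Z_2)$, and by Hilbert's irreducibility theorem we can arrange
that it maps onto $G_3$.  For $m\geq2$, squaring induces a bijection
from the kernel of $G_{m+1}\to G_m$ to the kernel of
$G_{m+2}\to G_{m+1}$.  So the subgroup maps onto every $G_m$, and is
all of $E_8(\Z_2)$.  The other groups are quotients of this one.
\end{proof}

\end{document}
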